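\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\K}{{\mathbb K}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\title[Classification of $C^*$-extensions without inverses]
{On the classification of $C^*$-extensions without inverses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all extensions of a separable $C^*$-algebra $A$ by a stable
Kirchberg algebra $B$, up to unitary equivalence and up to homotopy,
with no nuclearity or lifting assumption on $A$. The invariant consists
of the tensor norm $\nu$ which detects the lack of an inverse, and of a
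class in $KK^1(E_\nu,B)$, where $E_\nu$ is the extension of $A$ by
$\OO_2\otimes\K$ with that norm. Thus $\Ext(A,B)$ is a disjoint union of
Kasparov groups. For extensions by the compact operators the invariant
is complete after tensoring with $\OO_\infty$.
\end{abstract}

\maketitle

\section*{Introduction}

The work of Brown, Douglas and Fillmore, \cite{BDF}, and of Kasparov,
\cite{Ka}, identifies the invertible elements of the extension
semi-group $\Ext(A,B)$ with the group $KK^1(A,B)$. This accounts for all
extensions when $A$ is nuclear, but not in general, cf. \cite{An},
\cite{W}, \cite{Ki}, \cite{HT}. Manuilov and Thomsen recovered a group
by enlarging the class of trivial extensions, and proved that the
extensions of a suspension are classified up to homotopy by $E$-theory,
\cite{MT1}. They also found the limits of this approach. In \cite{MT2}
they showed that an extension of Wassermann, built from a property T
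group, is not semi-invertible, and that a variant of it has no inverse
up to homotopy. Such extensions belong to none of the groups that are
used to classify extensions. The theorems known to us which determine an
extension up to unitary equivalence, such as those of \cite{R1},
\cite{EK} and \cite{GLN}, require a nuclear quotient or a completely
positive lift. The purpose of this paper is to do without these
assumptions when the ideal is a stable Kirchberg algebra.

The obstruction in \cite{W} and \cite{MT2} is a tensor norm. Let $\LL$
be the algebra of bounded operators on $l^2$. An extension
$$
0\longrightarrow B\longrightarrow E\longrightarrow A\longrightarrow 0
$$
gives $A\odot\LL$ the $C^*$-norm $\nu$ inherited from
$(E\otimes_{\min}\LL)/(B\otimes_{\min}\LL)$. When $B$ is nuclear, $\nu$
is the minimal norm exactly when the extension is invertible, \cite{EH}.
We show that once this norm is known, the rest is $KK$-theory. For every
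norm $\nu$ which occurs there is, up to unitary equivalence, a unique
essential and non-unital extension
$$
0\longrightarrow \OO_2\otimes\K\longrightarrow E_\nu
\overset{q_\nu}{\longrightarrow} A\longrightarrow 0
$$
with norm $\nu$. Any extension with norm $\nu$ becomes invertible when it
is pulled back along $q_\nu$. Our main result, Theorem \ref{main}, is
that for every separable $A$ and every stable Kirchberg algebra $B$ these
pull-backs give a bijection
$$
\Ext(A,B)\;\cong\;\bigsqcup_{\nu}KK^1(E_\nu,B),
$$
where the set of norms does not depend on $B$. Kasparov's group is the
piece that belongs to the minimal norm. In particular, every extension
$\tau$ has an inverse in the sense of semi-group theory, i.e. there is a
$\sigma$ with $[\tau]+[\sigma]+[\tau]=[\tau]$. We obtain a similar
description of the homotopy classes, in which the groups are replaced by
direct limits, and deduce that $E$-theory with values in $B$ is a direct
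limit of Kasparov groups. Invertibility, semi-invertibility and
invertibility up to homotopy all turn out to depend on the norm alone.
For the ideal $\K$ we fall short of a full classification: the invariant
determines an extension only after tensoring with $\OO_\infty$. This is
enough to show that, in the same sense, automorphisms of the Calkin
algebra fix all extensions, invertible or not.

The method combines the dual algebras of Paschke and Higson, \cite{Pa},
\cite{Hi}, with the technique of full properly infinite projections in
relative commutants, which goes back to Cuntz, \cite{Cu}, and is central
in the classification work of Kirchberg and Gabe, cf. \cite{Ga}. Two
steps are needed to reach extensions without inverses. We extend
Kirchberg's Weyl--von Neumann theorem to completely positive maps which
need not vanish on the ideal, and we use the folding construction of
\cite{MT1} to obtain excision in the dual algebra for an extension which
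is not semi-split.

\section{An extension is determined by a norm and a $KK$-class}

\subsection{The invariants}

Throughout, $A$ is separable and the ideals of extensions are non-zero,
separable and stable. We write $\otimes$ for the minimal and $\odot$ for
the algebraic tensor product, $\dot m$ for the image of $m\in M(B)$ in
$Q(B)=M(B)/B$, and $A^+$ for $A$ with a new unit adjoined. A Kirchberg
algebra is a separable, simple, nuclear, purely infinite $C^*$-algebra.
We set
$$
J=\OO_2\otimes\K .
$$

An extension of $A$ by $B$ is identified with its Busby invariant
$\tau:A\to Q(B)$. Its middle algebra is
$E_\tau=\{(m,a)\in M(B)\oplus A:\dot m=\tau(a)\}$, with quotient map
$q_\tau:E_\tau\to A$. Two extensions are unitarily equivalent when they
are conjugate by a unitary in $M(B)$, and they have the same class in
$\Ext(A,B)$ when this holds after adding split extensions. The class
$[\tau]$ is invertible if and only if $\tau$ is semi-split, i.e. has a
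completely positive contractive lift, and the invertible classes form the
homotopy invariant group $KK^1(A,B)$, \cite{Ka}, \cite{Bl}. Since
$M_n(B)\cong B$, homomorphisms into $M_n(Q(B))$ are also regarded as
extensions. If $w$ is a partial isometry such that $w^*w\sigma=\sigma$
and $w\sigma w^*=\tau$, then $[\sigma]=[\tau]$, because $w$ dilates to a
unitary $2\times2$ matrix which is connected to the identity and
therefore lifts.

An extension $\tau$ is essential with non-unital middle algebra if and
only if its unitization $\tau^+:A^+\to Q(B)$ is injective. We then say
that $\tau$ is \emph{essential and non-unital}, and regard $E_\tau^+$ as
a unital subalgebra of $M(B)$. Every class has such a representative: add
the zero extension and a split extension with injective Busby invariant.

Let $\nu(\tau)=\|\cdot\|_\tau$ be the norm which $A\odot\LL$ inherits
from $(E_\tau\otimes\LL)/(B\otimes\LL)$. If $\tilde x\in M(B)\odot\LL$
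lifts $(\tau\otimes\id)(x)$ and $(e_n)$ is an approximate unit in $B$,
then
\begin{equation}\label{norm}
\|x\|_\tau=\max\Bigl\{\|x\|_{\min},\
\lim_{n}\|\tilde x(1-e_n\otimes1)\|\Bigr\},
\end{equation}
and the limit is the distance from $\tilde x$ to $B\otimes\LL$. It follows
that $\nu(\sigma\oplus\tau)$ is the maximum $\nu(\sigma)\vee\nu(\tau)$,
and that split extensions have the minimal norm. Hence $\nu(\tau)$
depends only on $[\tau]$, and
$$
\Ext_\nu(A,B)=\{[\tau]\in\Ext(A,B):\nu(\tau)=\nu\}
$$
is closed under addition. Let $\NN(A)$ be the set of norms of extensions
of $A$ by $J$. By Lemma \ref{embed} below it is also the set of norms of
extensions of $A$ by any other stable Kirchberg algebra. For
$\nu\in\NN(A)$ we fix an essential and non-unital extension
$\varepsilon_\nu$ of $A$ by $J$ with norm $\nu$, and denote its quotient
map by $q_\nu:E_\nu\to A$.

\begin{thm}\label{main}
Let $A$ be a separable $C^*$-algebra and $B$ a stable Kirchberg algebra.
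\begin{enumerate}
\item For every $\nu\in\NN(A)$ the map $q_\nu^*[\tau]=[\tau\circ q_\nu]$
is an isomorphism
$$
q_\nu^*:\Ext_\nu(A,B)\to KK^1(E_\nu,B).
$$
In particular, $\Ext_\nu(A,B)$ is a group.
\item Two essential and non-unital extensions of $A$ by $B$ are unitarily
equivalent if and only if they have the same norm $\nu$ and the same
image in $KK^1(E_\nu,B)$.
\end{enumerate}
\end{thm}

Since $KK^1(E_\nu,J)=0$, the case $B=J$ says that essential and
non-unital extensions by $\OO_2\otimes\K$ are classified by their norms.
This is the uniqueness of $E_\nu$ mentioned in the introduction.

\subsection{Comparison of norms}

A homomorphism $\theta:C\to B$ is non-degenerate when $\theta(C)B$ is
dense in $B$. It then induces a homomorphism $Q(C)\to Q(B)$, and we write
$\theta_*\tau$ for the composition of this map with $\tau:A\to Q(C)$.

\begin{lem}\label{embed}
If $\theta$ is non-degenerate then $\nu(\theta_*\tau)\le\nu(\tau)$, with
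equality when $\theta$ is injective. If $C$ is separable, stable and
nuclear, and $B$ is a stable Kirchberg algebra, then there is an
injective non-degenerate homomorphism $C\to B$.
\end{lem}

\begin{proof}
The first statement follows from (\ref{norm}), because $\theta$ carries
approximate units to approximate units, and its extension to $M(C)$ is
injective when $\theta$ is. For the second, $C$ embeds into $\OO_2$,
\cite{KP}, and $\OO_2$ embeds into $B$. The hereditary subalgebra of $B$
generated by the image of $C$ is simple, purely infinite and non-unital.
It is therefore stable, \cite{Z}, and hence isomorphic to $B$, \cite{Br}.
\end{proof}

In particular, every extension of $A$ by a nuclear ideal has its norm in
$\NN(A)$. We use the theorem of Effros and Haagerup in the following form,
\cite[Theorems 3.2 and 3.4]{EH}: an extension of a separable
$C^*$-algebra by a nuclear ideal is semi-split if it remains exact after
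tensoring with $\LL$, i.e. if its norm is the minimal one.

\begin{lem}\label{compare}
Let $\sigma$ and $\tau$ be extensions of $A$, possibly by different
ideals, and assume that the ideal of $\sigma$ is nuclear. The following
are equivalent.
\begin{enumerate}
\item $\nu(\sigma)\le\nu(\tau)$.
\item The extension $\sigma\circ q_\tau$ of $E_\tau$ is semi-split.
\item There is a completely positive contraction $\chi:E_\tau\to E_\sigma$
such that $q_\sigma\circ\chi=q_\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume (1), and let $y\in E_\tau\odot\LL$ and $x=(q_\tau\otimes\id)(y)$.
Then $\|x\|_\sigma\le\|x\|_\tau\le\|y\|_{\min}$, so (\ref{norm}) gives
$\|y\|_{\sigma\circ q_\tau}=\|y\|_{\min}$, and (2) follows. If $\psi$ is a
completely positive contractive lift of $\sigma\circ q_\tau$, then
$\chi=(\psi,q_\tau)$ satisfies (3). Finally, a map $\chi$ as in (3) takes
the ideal of $\tau$ into the ideal of $\sigma$. Hence $\chi\otimes\id$
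induces a contraction between the quotients which define the two norms,
and this gives (1).
\end{proof}

Thus $q_\nu^*[\tau]$ is defined as an element of $KK^1(E_\nu,B)$ whenever
$B$ is nuclear and $\nu(\tau)\le\nu$.

\subsection{A Weyl--von Neumann theorem}

Fix a strictly positive contraction $k\in B$. As in \cite{MT1}, a
\emph{unit sequence} is an approximate unit $0=e_0,e_1,e_2,\dots$ of
positive contractions in $C^*(k)$ such that $e_{n+1}e_n=e_n$, where each
$e_n$ is a function of $k$ vanishing near $0$. We always set
$f_n=(e_n-e_{n-1})^{1/2}$. Then $\sum f_n^2=1$ strictly and $f_nf_m=0$ for
$|n-m|\ge2$. A unit sequence can be chosen recursively so that $e_n$ is
as far out as we like and commutes as well as we like with a given finite
subset of $M(B)$.

Kirchberg algebras absorb $\OO_\infty$, \cite{KP}. A theorem of Farah and
Szab\'o, \cite[Theorem A]{FS}, therefore gives the following fact for a
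stable Kirchberg algebra $B$:
\begin{equation}\label{sat}
\parbox{0.8\textwidth}{The relative commutant of any separable subset of
$Q(B)$ contains a unital copy of $\OO_\infty$.}
\end{equation}
The next lemma is due to Kirchberg, cf. \cite[Section 6.3]{R2}. We include
the argument, since we need it for subalgebras of $M(B)$.

\begin{lem}\label{local}
Let $B$ be a stable Kirchberg algebra and $F\subseteq M(B)$ a unital
$C^*$-subalgebra. Every completely positive map $\phi:F\to B$ is a
point-norm limit of maps $x\mapsto b^*xb$ with $b\in B$.
\end{lem}

\begin{proof}
By nuclearity we may assume that $\phi=\beta\circ\gamma$, where
$\gamma:F\to M_n$ and $\beta:M_n\to B$ are completely positive. The matrix
$(\beta(e_{ij}))$ is positive and $B$ is stable, so
$\beta(e_{ij})=c_i^*c_j$ for some $c_1,\dots,c_n\in B$. Let $\omega$ be a
pure state of $B$. Its GNS representation extends to a faithful
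representation of $M(B)$ whose range contains no non-zero compact
operator. By the matrix version of Glimm's lemma, \cite[Section 1.7]{BO},
we may therefore assume that $\gamma(x)=(\omega(y_i^*xy_j))_{i,j}$ with
$y_i\in B$. Given a finite set $X\subseteq F$, excision of pure states,
\cite{AAP}, provides a positive $h\in B$ of norm one such that
$hy_i^*xy_jh$ is arbitrarily close to $\omega(y_i^*xy_j)h^2$ for $x\in X$.
Since $B$ is simple and purely infinite, there is a contraction $d\in B$
for which $c_i^*d^*h^2dc_j$ is arbitrarily close to $c_i^*c_j$. With
$b=\sum_jy_jhdc_j$, the element $b^*xb$ is then close to
$\sum_{i,j}\omega(y_i^*xy_j)c_i^*c_j=\phi(x)$ for $x\in X$.
\end{proof}

The absorption theorems of Kirchberg and of Elliott and Kucerovsky,
\cite{EK}, concern maps $\psi$ with $\psi(B)=0$. We need the weaker
hypothesis $\psi(B)\subseteq B$.

\begin{prop}\label{absorb}
Let $B$ be a stable Kirchberg algebra and $F\subseteq M(B)$ a separable
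$C^*$-algebra containing $B$ and $1$. Let $\psi:F\to M(B)$ be completely
positive with $\psi(B)\subseteq B$. Then there is a $V\in M(B)$ such that
$V^*xV-\psi(x)\in B$ for all $x\in F$.
\end{prop}

\begin{proof}
We may assume that $\|\psi\|\le1$. Let
$\{1,k^2\}\subseteq X_1\subseteq X_2\subseteq\cdots$ be finite
self-adjoint sets with dense union in the unit ball of $F$. We choose a
unit sequence and elements $b_n\in B$, in the order
$e_1,b_1,e_2,b_2,\dots$, such that for all $x\in X_n$,
\begin{align}
\|f_n\psi(x)-\psi(x)f_n\|&\le2^{-n},\label{a1}\\
\|b_n^*xb_n-f_n\psi(x)f_n\|&\le4^{-n},\label{a2}\\
\|b_n^*xb_m\|&\le4^{-n}\qquad(m\le n-2).\label{a3}
\end{align}
Condition (\ref{a1}) holds if each $e_n$ commutes well enough with
$\psi(X_{n+1})$. For the other two, consider the finite set
$$
Y_n=\{xb_mb_m^*x^*:x\in X_n,\ m\le n-2\}\subseteq B,
$$
which is known when $e_{n-1}$ is to be chosen. Since
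$\psi(Y_n)\subseteq B$, we can arrange that
$\|\psi(y)^{1/2}(1-e_{n-1})\psi(y)^{1/2}\|<16^{-n}$ for $y\in Y_n$. As
$f_n^2\le1-e_{n-1}$, this gives $\|f_n\psi(y)f_n\|<16^{-n}$. Lemma
\ref{local}, applied to $f_n\psi(\cdot)f_n$ and the set $X_n\cup Y_n$,
now yields a $b_n$ which satisfies (\ref{a2}) and
$\|b_n^*yb_n\|<16^{-n}$ for $y\in Y_n$. The last inequality implies
(\ref{a3}).

Let $S$ be a finite set of integers $\ge N$, all of the same parity, and
put $b_S=\sum_{n\in S}b_n$. By (\ref{a2}) and (\ref{a3}),
\begin{equation}\label{a4}
\Bigl\|b_S^*xb_S-\sum_{n\in S}f_n\psi(x)f_n\Bigr\|\le
\delta_N:=\sum_{n\ge N}(2n+1)4^{-n},\qquad x\in X_N .
\end{equation}
Taking $x=1$ shows that the elements $b_S$ are uniformly bounded and that
$\|b_Sk\|^2\le\|k(1-e_{N-1})k\|+\delta_N$. Taking $x=k^2$, and using that
the $f_n$ with $n\in S$ are orthogonal, we get
$$
\|kb_S\|^2\le\sup_{n\ge N}\|f_n\psi(k^2)f_n\|+\delta_N .
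$$
Both bounds tend to $0$ as $N\to\infty$, the second because
$\psi(k^2)\in B$. Hence the series $V_0=\sum_{n\ \mathrm{even}}b_n$ and
$V_1=\sum_{n\ \mathrm{odd}}b_n$ converge strictly in $M(B)$. Removing
finitely many terms does not change them modulo $B$, so (\ref{a4}) and
(\ref{a1}) give
$$
V_0^*xV_0+V_1^*xV_1\equiv\sum_nf_n\psi(x)f_n\equiv\psi(x)\pmod B
$$
for $x\in\bigcup_nX_n$, and therefore
$V_0^*xV_0+V_1^*xV_1-\psi(x)\in B$ for all $x\in F$. By (\ref{sat}) there
are $T_0,T_1\in M(B)$ whose images in $Q(B)$ are isometries with
orthogonal ranges which commute with the image of $F$. Set
$V=T_0V_0+T_1V_1$.
\end{proof}

\subsection{Excision in the relative commutant}

The following lemma is a form of the folding construction of Manuilov and
Thomsen, \cite[Section 4]{MT1}.

\begin{lem}\label{fold}
Let $C$ be a separable $C^*$-subalgebra of
$$
C_b([1,\infty),Q(B))/C_0([1,\infty),Q(B)).
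$$
There is a $*$-homomorphism $\rho:C\to Q(B)$ which takes each constant
function in $C$ to its value.
\end{lem}

\begin{proof}
By the Bartle--Graves theorem, $C$ is the image of a separable
$C^*$-algebra $\tilde C\subseteq C_b([1,\infty),M(B))$, and we may assume
that the constant functions in $C$ have constant lifts in $\tilde C$. Let
$(y_i)$ be a dense sequence in $\tilde C$ which includes a dense subset of
the constant functions in $\tilde C$. Choose
$1\le s_1\le s_2\le\cdots\to\infty$ such that
$\|y(s_{n+1})-y(s_n)\|\to0$ for all $y\in\tilde C$. Then choose a unit
sequence such that, for $n\ge2$ and $i\le n$,
$$
\|f_ny_i(s_n)-y_i(s_n)f_n\|\le2^{-n},\qquad
\|y_i(s_n)f_n\|\le\|\dot y_i(s_n)\|+2^{-n}.
$$
For all $y\in\tilde C$ it follows that $y(s_n)$ commutes asymptotically
with $f_{n-1}$, $f_n$ and $f_{n+1}$, and that
$\limsup\|y(s_n)f_n\|\le\limsup\|\dot y(s_n)\|$. Define a completely
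positive contraction $R:\tilde C\to M(B)$ by $R(y)=\sum_nf_ny(s_n)f_n$.

If $r_n\in B$ tend to $0$ in norm and $r_n^*r_m=r_nr_m^*=0$ for
$|n-m|\ge4$, then $\sum r_n$ converges in $B$. This applies to
$$
r_n=\sum_{|l-n|\le1}f_ny(s_n)f_nf_lz(s_l)f_l-f_ny(s_n)z(s_n)f_n ,
$$
since $f_n(f_{n-1}^2+f_n^2+f_{n+1}^2)=f_n$, and it shows that
$R(y)R(z)-R(yz)\in B$. It also shows that $R(y)\in B$ when
$\|\dot y(s)\|\to0$. So $R$ induces a $*$-homomorphism $\rho:C\to Q(B)$.
If $y_i$ is constant then $R(y_i)-y_i=\sum_n(f_ny_i-y_if_n)f_n\in B$, and
the last assertion follows by continuity.
\end{proof}

For the rest of the proof we fix $\nu\in\NN(A)$ and write $E=E_\nu$ and
$q=q_\nu$. For a homomorphism $\alpha:E\to Q(B)$, put
$$
D_\alpha=Q(B)\cap\alpha(E)',\qquad
I_\alpha=\{d\in D_\alpha:d\alpha(J)=0\}.
$$
Then $I_\alpha$ is an ideal in $D_\alpha$. A projection $r\in I_\alpha$
defines an extension $\sigma_r$ of $A$ by the formula
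$\sigma_r\circ q=r\alpha$.

\begin{lem}\label{excision}
The inclusion $I_\alpha\subseteq D_\alpha$ induces an isomorphism on $K_0$.
\end{lem}

\begin{proof}
It suffices to show that $K_*(D_\alpha/I_\alpha)=0$. Write
$J\cong J\otimes\OO_2^{\otimes\infty}$. The unitary group of
$\OO_2\otimes\OO_2$ is connected, so the canonical generators of two
consecutive tensor factors are joined by a path of Cuntz pairs in the
product of these two factors. This gives norm-continuous paths of
isometries $v_1(s),v_2(s)\in M(J)$, $s\ge1$, such that
$\sum_iv_i(s)v_i(s)^*=1$, and which commute asymptotically with every
element of $J$. Let $u(s)$ be a continuous approximate unit in $J$ which
is quasi-central for $E$. After slowing $u$ down we may assume that
$v_i(s)$ commutes asymptotically with $u(s)$, and with $yu(s)$ for all
$y\in E$. Set $x_i(s)=v_i(s)u(s)\in J$. Up to terms which tend to $0$,
$$
yx_i\approx yuv_i\approx v_iyu\approx x_iy\quad(y\in E),\qquad
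x_i^*x_i=u^2,\qquad x_1x_1^*+x_2x_2^*\approx u^2 .
$$

Let $S\subseteq D_\alpha$ be a separable unital $C^*$-subalgebra. Apply
Lemma \ref{fold} to the algebra generated by the paths $\alpha(x_i(s))$
and the constant functions with values in $S\cup\alpha(E)$, and let $t_i$
be the image of $\alpha(x_i(\cdot))$. Then $t_1$ and $t_2$ commute with
$\alpha(E)$ and with $S$, while $1-t_i^*t_i$ and $1-t_1t_1^*-t_2t_2^*$
annihilate $\alpha(J)$. The natural map $\iota:S\to D_\alpha/I_\alpha$
therefore satisfies $\iota=t_1\iota t_1^*+t_2\iota t_2^*$, where the $t_i$
form a Cuntz pair modulo $I_\alpha$. Hence $\iota_*=2\iota_*$ on
$K$-theory, i.e. $\iota_*=0$. Every class in $K_*(D_\alpha/I_\alpha)$
comes from the image of some such $S$, so this proves the lemma.
\end{proof}

\begin{lem}\label{full}
Let $B$ be a stable Kirchberg algebra, $\tau$ an essential and non-unital
extension of $A$ by $B$ with norm $\nu$, and $\beta$ a semi-split
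extension of $E$ by $B$. Set
$$
\alpha=(\tau\circ q)\oplus\beta:E\to M_2(Q(B)).
$$
Then $\alpha$ is semi-split, and $p=1\oplus0$ is a full and properly
infinite projection in $I_\alpha$.
\end{lem}

\begin{proof}
By Lemma \ref{compare}, $\alpha$ is semi-split. Let
$\psi_0:E^+\to M_2(M(B))$ be a unital completely positive lift of
$\alpha^+$. Put $F=E_\tau^+\subseteq M(B)$. Lemma \ref{compare}, now used
with $\sigma=\varepsilon_\nu$, gives a unital completely positive map
$\chi:F\to E^+$ which induces the identity on $A^+$. In particular,
$\chi(B)\subseteq J$.

Let $d\in I_\alpha$ be positive, and let $c\in M_2(M(B))$ be a positive
lift of $d^{1/2}$. The map $\psi(x)=c\psi_0(\chi(x))c$ lifts
$d\alpha^+(\chi(x))$, so it takes $B$ into $M_2(B)$. Since the Hilbert
modules $B\oplus B$ and $B$ are isomorphic, Proposition \ref{absorb} gives
a row $v\in pM_2(Q(B))$ such that $v^*\dot xv=d\alpha^+(\chi(x))$ for
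$x\in F$. If $x\in F$ and $y\in E^+$ have the same image in $A^+$, then
$\chi(x)-y\in J$ and $p\alpha^+(y)=\dot x\oplus0$. It follows that
$$
v^*\alpha^+(y)v=d\alpha^+(y),\qquad y\in E^+ .
$$
In particular $v^*v=d$. Expanding the product, and using that $d$
commutes with $\alpha(E)$, we find that
$$
(\alpha(y)v-v\alpha(y))^*(\alpha(y)v-v\alpha(y))=0 .
$$
Thus $v\in D_\alpha$. Then $v=pv\in I_\alpha$ and $d=v^*pv$, which proves
that $p$ is full. It is properly infinite by (\ref{sat}), applied to
$\alpha(E)\cup\{p\}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use a theorem of Cuntz, \cite{Cu}, \cite[Proposition 4.1.4]{R2}: if a
$C^*$-algebra $I$ contains a full properly infinite projection, then every
element of $K_0(I)$ is the class of such a projection, and two such
projections with the same class are Murray--von Neumann equivalent.

We begin with uniqueness. Let $\tau_1$ and $\tau_2$ be essential and
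non-unital extensions with norm $\nu$ such that
$[\tau_1\circ q]=[\tau_2\circ q]$. By taking infinite repeats of the split
extensions involved, we find a single split extension $\pi$ of $E$ such
that $(\tau_1\circ q)\oplus\pi$ and $(\tau_2\circ q)\oplus\pi$ are
unitarily equivalent. Set
$$
\alpha=(\tau_1\circ q)\oplus(\tau_2\circ q)\oplus\pi ,
$$
and let $p_1,p_2,p_3\in D_\alpha$ be the three diagonal projections. Then
$p_1+p_3$ is equivalent to $p_2+p_3$ in $D_\alpha$, so $[p_1]=[p_2]$ in
$K_0(D_\alpha)$. By Lemma \ref{excision} the same is true in
$K_0(I_\alpha)$. Both projections are full and properly infinite in
$I_\alpha$ by Lemma \ref{full}, and hence they are equivalent. A partial
isometry between them is given by a unitary $u\in Q(B)$ with
$u\tau_1u^*=\tau_2$. In particular $[\tau_1]=[\tau_2]$, so $q^*$ is
injective on $\Ext_\nu(A,B)$.

To obtain (2) we must replace $u$ by a unitary which lifts to $M(B)$. What
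we have just proved applies to the pair $\tau_2\oplus0$ and $\tau_2$. It
gives a unitary row $z\in M_{1,2}(Q(B))$ with
$z(\tau_2\oplus0)z^*=\tau_2$. The unitary $z(1\oplus u^*)z^*$ commutes
with $\tau_2(A)$, so $u'=z(1\oplus u^*)z^*u$ also conjugates $\tau_1$ to
$\tau_2$, and $[u']=0$ in $K_1(Q(B))$. As $Q(B)$ is simple and purely
infinite, \cite{Z}, $u'$ is connected to $1$, \cite{Cu}, and therefore
lifts. The converse implication in (2) is clear.

It remains to show that $q^*$ is surjective. Let $\beta$ be a semi-split
extension of $E$ by $B$. By Lemma \ref{embed} there is an essential and
non-unital extension $\tau$ of $A$ by $B$ with norm $\nu$. Let $\alpha$
and $p$ be as in Lemma \ref{full}. By Lemma \ref{excision} and the theorem
of Cuntz there is a full properly infinite projection $r\in I_\alpha$ such
that $[r]=[1-p]$ in $K_0(D_\alpha)$. For some $n$ the projections
$r\oplus1_n$ and $(1-p)\oplus1_n$ are then equivalent in
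$M_{n+1}(D_\alpha)$, and consequently
$$
[\sigma_r\circ q]+n[\alpha]=[\beta]+n[\alpha].
$$
Since $[\alpha]$ is invertible, $[\sigma_r\circ q]=[\beta]$. In particular
$\sigma_r\circ q$ is semi-split, so $\nu(\sigma_r)\le\nu$ by Lemma
\ref{compare}. On the other hand, $p$ is equivalent in $I_\alpha$ to a
subprojection $r'$ of $r$, because $r$ is full and properly infinite. Thus
$[\sigma_r]=[\tau]+[\sigma_{r-r'}]$ and $\nu(\sigma_r)\ge\nu$. Hence
$[\sigma_r]\in\Ext_\nu(A,B)$, and $q^*$ is an additive bijection onto
$KK^1(E,B)$. \qed

\subsection{Some consequences}

Let $0_\nu$ be the neutral element of the group $\Ext_\nu(A,B)$. These are
the only idempotents in $\Ext(A,B)$, and $0_\nu+0_\mu=0_{\nu\vee\mu}$.
Since $[\varepsilon_\nu]$ is idempotent, $0_\nu=[\theta_*\varepsilon_\nu]$
for every injective non-degenerate $\theta:J\to B$. When $\nu\le\mu$,
addition of $0_\mu$ defines a homomorphism
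\begin{equation}\label{connect}
KK^1(E_\nu,B)\to KK^1(E_\mu,B),\qquad q_\nu^*[\tau]\mapsto q_\mu^*[\tau].
\end{equation}
These maps form an inductive system, and the sum of two classes with norms
$\nu$ and $\mu$ is computed by adding their images in
$KK^1(E_{\nu\vee\mu},B)$. This describes the semi-group $\Ext(A,B)$
completely.

\begin{cor}\label{inverse}
Let $B$ be a stable Kirchberg algebra. Then $\Ext(A,B)$ is an inverse
semi-group whose semi-lattice of idempotents is
$\NN(A)\cong\Ext(A,\OO_2\otimes\K)$. Moreover, $[\sigma]$ is a summand of
$[\tau]$ if and only if $\nu(\sigma)\le\nu(\tau)$.
\end{cor}

\begin{proof}
Only the last statement needs comment. If $\nu(\sigma)\le\nu=\nu(\tau)$,
then $[\sigma]+0_\nu$ and $[\tau]$ lie in the same group, so the first is
a summand of the second. The converse follows from (\ref{norm}).
\end{proof}

A summand of a semi-invertible extension is semi-invertible. So for such
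ideals semi-invertibility, in the sense of \cite{MT2}, is a property of
the norm. We also obtain a classification of the middle algebras, relative
to a quotient which need not be nuclear. For extensions of Kirchberg
algebras satisfying the UCT, compare R\o rdam's theorem in \cite{R1}.

\begin{cor}\label{algebras}
Let $\tau_i$ be an essential and non-unital extension of $A$ by a stable
Kirchberg algebra $B_i$, $i=1,2$. There is an isomorphism
$E_{\tau_1}\to E_{\tau_2}$ which induces the identity on $A$ if and only
if the extensions have the same norm $\nu$ and some invertible element of
$KK(B_1,B_2)$ carries $q_\nu^*[\tau_1]$ to $q_\nu^*[\tau_2]$.
\end{cor}

\begin{proof}
The conditions are clearly necessary. By the Kirchberg--Phillips theorem,
\cite{Ph}, an invertible element of $KK(B_1,B_2)$ is the class of an
isomorphism $\theta$. Apply Theorem \ref{main}(2) to $\theta_*\tau_1$ and
$\tau_2$.
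\end{proof}

For an extension $\tau$ by $\K$, let $\tau\otimes1$ be its image under
$\K\to\K\otimes\OO_\infty$. This inclusion is non-degenerate and a
$KK$-equivalence, so Theorem \ref{main} and Lemma \ref{embed} give the
following version of the Brown--Douglas--Fillmore theorem.

\begin{cor}\label{compact}
Let $\sigma$ and $\tau$ be essential and non-unital extensions of $A$ by
$\K$. Then $\sigma\otimes1$ and $\tau\otimes1$ are unitarily equivalent if
and only if $\sigma$ and $\tau$ have the same norm $\nu$ and the same
class in the $K$-homology group $KK^1(E_\nu,\mathbb C)$.
\end{cor}

Farah has recently proved that $[\Theta\circ\alpha]=[\alpha]$ for every
automorphism $\Theta$ of the Calkin algebra and every semi-split extension
$\alpha$ of a separable $C^*$-algebra by $\K$, \cite[Theorem B]{Fa}. He
records Higson's question whether this holds for all extensions. After
tensoring with $\OO_\infty$ it does.

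\begin{cor}\label{calkin}
Let $\Theta$ be an automorphism of $Q(\K)$ and $\tau$ an essential and
non-unital extension of $A$ by $\K$. Then $(\Theta\circ\tau)\otimes1$ is
unitarily equivalent to $\tau\otimes1$.
\end{cor}

\begin{proof}
Let $\nu=\nu(\tau)$. The extension $\tau\circ q_\nu$ is semi-split, so
$[\Theta\circ\tau\circ q_\nu]=[\tau\circ q_\nu]$ by Farah's theorem. Lemma
\ref{compare} gives $\nu(\Theta\circ\tau)\le\nu$, and the same argument
for $\Theta^{-1}$ gives equality. Now use Corollary \ref{compact}.
\end{proof}

\section{Classification up to homotopy}

\subsection{Homotopy of norms}

Set $IB=C[0,1]\otimes B$. Two extensions are homotopic when they are the
evaluations at $0$ and $1$ of an extension $A\to Q(IB)$. Unitarily
equivalent extensions are homotopic and split extensions are homotopic to
zero, so the semi-group $\Ext_h(A,B)$ of homotopy classes is a quotient of
$\Ext(A,B)$. For $\nu,\mu\in\NN(A)$ we write $\nu\sim\mu$ when
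$\varepsilon_\nu$ and $\varepsilon_\mu$ are homotopic. The equivalence
classes are the elements of $\Ext_h(A,J)$. Each of them is directed,
because $\nu\sim\mu$ implies $\nu\vee\mu\sim\nu\vee\nu=\nu$.

\begin{thm}\label{homotopy}
Let $B$ be a stable Kirchberg algebra, and let $\tau_0,\tau_1$ be
extensions of $A$ by $B$ with norms $\nu_0,\nu_1$. They are homotopic if
and only if there is a $\mu\in\NN(A)$ such that
$$
\mu\ge\nu_0\vee\nu_1,\qquad\mu\sim\nu_0\sim\nu_1,\qquad
q_\mu^*[\tau_0]=q_\mu^*[\tau_1].
$$
Consequently, with the connecting maps $(\ref{connect})$,
$$
\Ext_h(A,B)\;\cong\bigsqcup_{c\,\in\,\Ext_h(A,J)}\
\varinjlim_{\nu\in c}\,KK^1(E_\nu,B).
$$
\end{thm}

\begin{proof}
Let $\Phi:A\to Q(IB)$ be a homotopy from $\tau_0$ to $\tau_1$, and put
$\mu=\nu(\Phi)$. Since $IB$ is nuclear, Lemma \ref{embed} shows that
$\mu\in\NN(A)$ and that $\mu\ge\nu_0\vee\nu_1$. By Lemma \ref{compare} the
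homotopy $\Phi\circ q_\mu$ is semi-split. Hence
$q_\mu^*[\tau_0]=q_\mu^*[\tau_1]$ by homotopy invariance of $KK$-theory.

Choose an injective non-degenerate homomorphism $\theta:IB\to J$, and
define $r_s:IB\to IB$ by $r_s(f)(t)=f(st)$. The maps $\theta\circ r_s$,
$0\le s\le1$, form a non-degenerate homomorphism $IB\to IJ$. Applied to
$\Phi$, it gives a homotopy between $\theta_*\Phi$ and
$(\theta\circ\iota)_*\tau_0$, where $\iota:B\to IB$ is the inclusion of
the constant functions. These two extensions by $J$ have norms $\mu$ and
$\nu_0$, so their classes are $[\varepsilon_\mu]$ and
$[\varepsilon_{\nu_0}]$ by Theorem \ref{main}. Thus $\mu\sim\nu_0$, and
$\mu\sim\nu_1$ by symmetry.

Conversely, assume that $\mu$ has the stated properties. An injective
non-degenerate homomorphism $J\to B$ carries homotopies to homotopies, so
$0_\mu$ is homotopic to $0_{\nu_i}$. Hence $[\tau_i]=[\tau_i]+0_{\nu_i}$
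is homotopic to $[\tau_i]+0_\mu$. The two classes $[\tau_0]+0_\mu$ and
$[\tau_1]+0_\mu$ have norm $\mu$ and the same image in $KK^1(E_\mu,B)$, so
they are equal by Theorem \ref{main}. The last formula restates the
criterion just proved.
\end{proof}

\subsection{Inverses up to homotopy and $E$-theory}

\begin{cor}\label{hinv}
An extension $\tau$ of $A$ by a stable Kirchberg algebra is invertible up
to homotopy if and only if $\nu(\tau)$ is homotopic to the minimal norm.
\end{cor}

\begin{proof}
Put $\nu=\nu(\tau)$. If $\nu\sim\min$ then $0_\nu$ is homotopic to zero,
and the inverse of $[\tau]$ in $\Ext_\nu(A,B)$ is an inverse up to
homotopy. If $\tau\oplus\sigma$ is homotopic to zero and
$\mu=\nu(\sigma)$, then $\nu\vee\mu\sim\min$ by Theorem \ref{homotopy}.
Hence $\nu=\nu\vee\min\sim\nu\vee\mu\sim\min$.
\end{proof}

By \cite{MT1}, $\Ext_h(SA,B)$ is a group which is isomorphic to $E(A,B)$
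for every separable stable $B$. In particular $\Ext_h(SA,J)$ is a group
consisting of idempotents, so all norms in $\NN(SA)$ are homotopic.
Theorem \ref{homotopy} then takes the following form.

\begin{cor}\label{etheory}
For every separable $A$ and every stable Kirchberg algebra $B$,
$$
E(A,B)\;\cong\;\varinjlim_{\nu\in\NN(SA)}KK^1(E_\nu,B),
$$
where $E_\nu$ runs through the essential and non-unital extensions of $SA$
by $\OO_2\otimes\K$.
\end{cor}

\section{Both invariants are large for property T groups}

\subsection{Wassermann's extension}

Let $G$ be a countable group with property T which has a sequence of
pairwise inequivalent finite-dimensional irreducible representations
$\pi_k$ on spaces $H_k$. An example is $SL_3(\mathbb Z)$. Let
$H=\bigoplus_kH_k$, let $u_g$ be the image of $\bigoplus_k\pi_k(g)$ in the
Calkin algebra, and let $A$ be the $C^*$-algebra generated by the $u_g$.
The inclusion $\tau:A\to Q(\K(H))$ is the extension studied in \cite{W}
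and \cite{MT2}. Put $\nu=\nu(\tau)$.

For an infinite set $X\subseteq\mathbb N$, let $\tau^X$ be the compression
of $\tau$ to $\bigoplus_{k\in X}H_k$. Let $B=\K(H)\otimes\OO_\infty$. For
$m=(m_k)\in\prod\mathbb Z$, choose non-zero projections $r_k\in\OO_\infty$
with classes $m_k\in K_0(\OO_\infty)=\mathbb Z$. Let $\tau_m$ be the
compression of $\tau\otimes1$ by the projection
$\sum_k1_{H_k}\otimes r_k\in M(B)$, which commutes with its range. Thus
$\tau_m(u_g)$ is the image of $\sum_k\pi_k(g)\otimes r_k$.

\begin{thm}\label{example}
\begin{enumerate}
\item $\nu(\tau^X)\le\nu(\tau^Y)$ if and only if $X\setminus Y$ is finite.
\item Every $\tau_m$ has norm $\nu$, and $m\mapsto q_\nu^*[\tau_m]$ embeds
the group $\prod\mathbb Z/\bigoplus\mathbb Z$ into the cokernel of
$$
q_\nu^*:KK^1(A,B)\to KK^1(E_\nu,B).
$$
\end{enumerate}
\end{thm}

\begin{proof}
As in \cite{W} and \cite{MT2}, we test with the Kazhdan projection
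$p\in C^*(G)$, which acts in each representation as the projection onto
the invariant vectors. For an infinite set $Z\subseteq\mathbb N$, identify
$l^2$ with $\bigoplus_{k\in Z}\overline H_k$. Let
$p_Z\in A\otimes_{\max}\LL$ be the image of $p$ under the representation
$g\mapsto u_g\otimes\bigoplus_{k\in Z}\overline\pi_k(g)$. By Schur's
lemma, $(\pi_j\otimes\overline\pi_k)(p)$ is zero for $j\ne k$ and a rank
one projection $\eta_k$ for $j=k$. Hence $p_Z$ vanishes in
$A\otimes\LL(\overline H_k)$ for each $k\in Z$, and therefore also in
$A\otimes\LL$.

(1) By (\ref{norm}), $\|p_Z\|_{\tau^X}$ is the distance from
$\sum_{k\in X\cap Z}\eta_k$ to $\K\otimes\LL$. This is $0$ if $X\cap Z$ is
finite and $1$ otherwise. If $X\setminus Y$ is infinite, then
$Z=X\setminus Y$ shows that $\nu(\tau^X)\not\le\nu(\tau^Y)$. If it is
finite, $\tau^X$ is a summand of $\tau^Y$.

(2) For a finite sum $x=\sum_gu_g\otimes y_g$, the limit in (\ref{norm})
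equals $\limsup_k\|\sum_g\pi_k(g)\otimes y_g\|$, both for $\tau$ and for
$\tau_m$, since the $r_k$ are non-zero. So $\nu(\tau_m)=\nu$. Non-zero
projections over $\OO_\infty$ with the same $K_0$-class are equivalent.
It follows that $m\mapsto[\tau_m]$ is well defined and additive, and it
clearly vanishes on $\bigoplus\mathbb Z$.

Suppose that $q_\nu^*[\tau_m]=q_\nu^*[\lambda]$ for a semi-split extension
$\lambda$ of $A$. Then $[\tau_m]=[\tau_0]+[\lambda]$ by Theorem
\ref{main}. Hence there are semi-split extensions $\lambda_1,\lambda_2$
and a unitary $U\in M_2(M(B))$ which conjugates $\tau_m\oplus\lambda_1$ to
$\tau_0\oplus\lambda_2$. Let $r_k'$ be the projections which define
$\tau_0$, and set
$$
P_k=(\eta_k\otimes r_k)\oplus0,\qquad P_k'=(\eta_k\otimes r_k')\oplus0 ,
$$
regarded as projections in $M_2(B)\otimes\LL(\overline H_k)$. The
extensions $\lambda_i$ have the minimal norm, so they annihilate
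$p_{\mathbb N}$. Comparing the two images of $p_{\mathbb N}$ modulo
$M_2(B)\otimes\LL$, we find that
$$
T=\sum_k\bigl((U\otimes1)P_k(U^*\otimes1)-P_k'\bigr)\in M_2(B)\otimes\LL .
$$
The $k$-th summand $T_k$ is the product of $T$ with the projection onto
$\overline H_k$. Given $\delta>0$, choose $e\in M_2(B)$ with
$\|T-(e\otimes1)T\|<\delta$. Since $P_k$ and $P_k'$ are supported on
$H_k$, the norms of $(eU\otimes1)P_k$ and $(e\otimes1)P_k'$ tend to $0$.
Thus $\limsup\|T_k\|\le\delta$. For large $k$ the projections $P_k$ and
$P_k'$ therefore have the same $K_0$-class, i.e. $m_k=0$.
\end{proof}

\subsection{Some remarks}

The map $q_\nu$ is always an equivalence in $E$-theory, since $J$ is
$E$-equivalent to zero. Theorem \ref{example} shows that it can be far
from a $KK$-equivalence. This is what allows the Kasparov group of $E_\nu$
to accommodate extensions of $A$ which have no inverse. The multiplicities
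$m_k$ are of the kind used in \cite{MT2} to obstruct inverses up to
homotopy. For the ideal $\K$ they are non-negative, whereas for
$\K\otimes\OO_\infty$ they can take either sign.

For the same reason Theorem \ref{main} does not hold for $B=\K$. By
\cite[Theorem D]{Fa} there is a separable $A$ for which the Fredholm index
of a fixed unitary maps $\Ext(A,\K)$ onto the non-positive integers, so
that $\Ext(A,\K)$ is not an inverse semi-group. We do not know what must
be added to the invariants of Corollary \ref{compact} in order to remove
the factor $\OO_\infty$. Nor do we have an intrinsic description of the
norms on $A\odot\LL$ which belong to $\NN(A)$.

\end{document}
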